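\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=magenta,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assump}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}

\title[Stable singularities of non-concave curvature flows]{Stable singularities of hypersurfaces expanding by non-concave curvature functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Inverse curvature flow, non-concave curvature function, stable singularity, fully nonlinear equation, generic regularity.}
\subjclass[2020]{Primary 53E10; Secondary 35J60, 35K55, 35B65}

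\begin{document}

\begin{abstract}
Li, Wang and Wei showed that convex surfaces expanding by $F^{-\alpha}$, $0<\alpha\le1$, remain smooth without any concavity assumption on $F$. We show that this fails in every dimension $n\ge5$, and that it is not restored by perturbing the initial hypersurface. For each $\alpha>0$ we find a smooth, symmetric, homogeneous and uniformly elliptic $F$ whose flow in a space form becomes singular in finite time for a $C^2$-open and $C^1$-dense set of strictly convex initial hypersurfaces. The same is true for contracting flows. The reason is that a singular solution of Nadirashvili and Vl\u adu\c t is stable under $C^0$ perturbations, once its equation is suitably chosen. In particular, generic regularity fails for fully nonlinear uniformly elliptic and parabolic equations.
\end{abstract}

\maketitle

\section{Introduction}

Denote by $\R^{n+1}(\kappa)$, $\kappa=0,1,-1$, the Euclidean space, the sphere and the hyperbolic space. We study closed hypersurfaces $M_t=X(M,t)$ in $\R^{n+1}(\kappa)$ which satisfy
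\begin{equation}\label{flow}
\frac{\partial}{\partial t}X=F^{-\alpha}\nu ,
\end{equation}
where $\alpha>0$, $\nu$ is the outward unit normal, and $F>0$ is a function of the principal curvatures $\lambda=(\lambda_1,\dots,\lambda_n)$. Our curvature functions belong to the following class.

\begin{assump}\label{ass}
The function $F$ is smooth and symmetric on $\R^n\setminus\{0\}$, and
\begin{itemize}
\item[(i)] $\partial F/\partial\lambda_i>0$ for $i=1,\dots,n$;
\item[(ii)] $F(k\lambda)=kF(\lambda)$ for $k>0$, and $F(1,\dots,1)=n$.
\end{itemize}
\end{assump}

By homogeneity, the derivatives of such an $F$ lie between two positive constants. So \eqref{flow} is uniformly parabolic as long as $F$ is bounded above and below, whether or not $M_t$ stays convex. A strictly convex $M_0$ has a smooth solution on a maximal interval $[0,T)$. If $\kappa\le0$ and $\alpha\le1$, then $T=\infty$ when $F$ is concave, and by Li, Wang and Wei \cite{LWW} also when $n=2$ and $F$ is arbitrary. Our main result is that in higher dimensions some further condition on $F$ is needed, even for generic initial data.

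\begin{thm}\label{thm-flow}
Let $n\ge5$, $\alpha>0$ and $\epsilon>0$. There is a function $F$ satisfying Assumption \ref{ass} with the following property. Let $\Sigma$ be any smooth closed embedded strictly convex hypersurface in $\R^{n+1}(\kappa)$, and let $\delta>0$. Then there is a non-empty set $\mathcal U$ of smooth strictly convex hypersurfaces, open in the $C^2$ topology, such that for every $M_0\in\mathcal U$ the maximal smooth solution of \eqref{flow} satisfies:
\begin{itemize}
\item[(i)] $T<\delta$, and the second fundamental form $A$ has $\limsup_{t\to T}\max_{M_t}|\nabla A|=\infty$;
\item[(ii)] each $M_t$, $0\le t<T$, is a normal graph over $\Sigma$ with $C^1$ norm less than $\delta$;
\item[(iii)] $F$ stays between two positive constants on $M\times[0,T)$.
\end{itemize}
If $\Sigma$ is a geodesic sphere, we may also require that $\max_i\lambda_i<(1+\epsilon)\min_i\lambda_i$ on every $M_0\in\mathcal U$. The same statement holds for the contracting flow $\partial_tX=-F^\alpha\nu$.
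\end{thm}

Thus the strictly convex hypersurfaces which become singular under this flow contain a set that is open in $C^2$ and dense in $C^1$. The singularity forms while the speed is bounded and the equation is uniformly parabolic.

Theorem \ref{thm-flow} comes from a result on the equations $u_t=G(D^2u)$ and $G(D^2u)=0$. Identify $\R^5$ with the trace-free symmetric $3\times3$ matrices, with $|x|^2=\tr x^2$. For $z=(x,y)\in\R^5\times\R^{n-5}$ put
\begin{equation}\label{w}
w(z)=\frac{\sqrt6\,\tr x^3}{|x|^{3-d}},\qquad d=\frac95 .
\end{equation}
This function is $C^{1,4/5}$ and no better.

\begin{thm}\label{thm-pde}
Let $n\ge5$ and $4/5<\gamma<1$. There are $\epsilon>0$ and a smooth uniformly elliptic operator $G$, depending only on the eigenvalues of its argument, with the following properties.
\begin{itemize}
\item[(i)] If $u\in C(\bar B_1)$ is a viscosity solution of $G(D^2u)=0$ with $|u-w|\le\epsilon$ on $\partial B_1$, then $u\notin C^{1,\gamma}(\bar B_{1/2})$.
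\item[(ii)] If $u\in C(\bar B_1\times[0,\infty))$ is a viscosity solution of $u_t=G(D^2u)$ with $|u-w|\le\epsilon$ on the parabolic boundary, then $u(\cdot,t)\notin C^{1,\gamma}(\bar B_{1/2})$ for every $t\ge1$.
\end{itemize}
\end{thm}

No symmetry is imposed on $u$, and the data may be polynomials. So classical solvability fails on a $C^0$-open set of data.

Expanding flows with concave speeds go back to Gerhardt \cite{Ge90} and Urbas \cite{Ur90}, who proved that star-shaped admissible hypersurfaces in $\R^{n+1}$ become round when $\alpha=1$. Other powers, inverse concave speeds and the other space forms were treated in \cite{Ur91,Ge11,Ge14,Ge15,Sc}. All of these works use a second derivative condition on $F$, both for the curvature bound and for Krylov's H\"older estimate \cite{Kr}. For surfaces, Andrews \cite{An04,An10} removed this condition from the H\"older estimate and from the contracting flow, and Li, Wang and Wei \cite{LWW} removed it from the expanding flow. Loss of convexity is known for some contracting flows \cite{AMZ} and for expanding flows with $\alpha>1$ \cite{KS}. For the speeds in Assumption \ref{ass}, loss of convexity is not a singularity.

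Non-classical solutions of uniformly elliptic equations were discovered by Nadirashvili and Vl\u adu\c t \cite{NV07}. The five-dimensional example built on Cartan's cubic is due to Nadirashvili, Tkachev and Vl\u adu\c t \cite{NTV}, and the function \eqref{w} is from \cite{NV13}. See \cite{Chu} for recent work on singular solutions. Silvestre \cite{Si} gave a solution of a uniformly parabolic equation with an isolated singularity, verified numerically. In the other direction, Savin \cite{Sa} showed that solutions close to a smooth one are smooth, and Armstrong, Silvestre and Smart \cite{ASS} proved partial regularity. The examples above are individual solutions, and the equation is made to fit them. To our knowledge, none of them was known to survive a perturbation of the data.

We use the freedom left in that fitting. The function $w$ determines its operator only on a two-dimensional cone of eigenvalues, so the linearized operator at $w$ can largely be prescribed. In \S\ref{sec-F} we choose it to diffuse strongly along the orbits of $SO(3)$, and in such a way that its spherical part is symmetric. In \S\ref{sec-lin} we prove the key fact: every solution of the linearized equation which grows at most slightly faster than $w$ comes from a symmetry. Hence $w$ has no unstable direction. In \S\ref{sec-stab} we deduce, by a compactness argument in the style of \cite{CC,Sa}, that an approximate solution which is close to $w$ at one scale is close to a moved copy of $w$ at all smaller scales. Stability of singularities has precedents for harmonic maps \cite{HL}, where it rests on energy minimality. Finally, in \S\ref{sec-flow} we place a small smoothed copy of $w$ at an umbilic point of $\Sigma$.

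We do not know whether Theorem \ref{thm-flow} holds for $n=3,4$. Nor do we determine whether $|A|$ itself is unbounded at the first singular time.

\section{Notations and preliminaries}

\subsection{Evolution equations}
Write the flow as $\partial_tX=-\Phi\nu$, where $\Phi=-F^{-\alpha}$ in the expanding case and $\Phi=F^\alpha$ in the contracting case. In both cases $\dot\Phi=d\Phi/dF>0$. Put
\[
\cL=\partial_t-\dot\Phi\dot F^{ij}\nabla_i\nabla_j,\qquad Q=\dot\Phi\dot F^{ij}h_i^kh_{kj}.
\]
Then (see \cite[\S2]{LWW}; the formulas hold in all dimensions)
\begin{equation}\label{evol}
\partial_t\nu=\nabla\Phi,\qquad \cL\Phi=\big(Q+\kappa\dot\Phi\dot F^{ij}g_{ij}\big)\Phi .
\end{equation}

\subsection{Viscosity solutions}
Let $Q_r=B_r\times(-r^2,0]\subset\R^n\times\R$. We write $\cM^\pm$ for Pucci's operators, with ellipticity constants wide enough to cover all the operators in \S\S\ref{sec-F}--\ref{sec-stab}. Differential inequalities for continuous functions are meant in the viscosity sense. We use the following standard facts \cite{CC,CIL,Wa}.
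\begin{itemize}
\item[(V1)] If $u_t\le G(D^2u)+c$ and $\bar u_t\ge G(D^2\bar u)$ with $G$ uniformly elliptic, then $v=u-\bar u$ satisfies $v_t\le\cM^+(D^2v)+c$.
\item[(V2)] If $v_t\le\cM^+(D^2v)+\psi$ in a cylinder, with $\psi\ge0$ continuous, then $\sup v$ exceeds the supremum on the parabolic boundary by at most $C\|\psi\|_{L^{n+1}}$.
\item[(V3)] Let $|v|\le1$ in $Q_1$. Suppose there are continuous functions $v^\pm$ with $|v^\pm-v|\le\delta$, $v^+_t\le\cM^+(D^2v^+)+\delta$ and $v^-_t\ge\cM^-(D^2v^-)-\delta$. Then $|v(p)-v(p')|\le C(|p-p'|^\vartheta+\delta)$ for $p,p'\in Q_{1/2}$. Here $|p-p'|$ is the parabolic distance and $\vartheta>0$ is universal.
\end{itemize}
For $\delta=0$, (V3) is the Krylov--Safonov estimate. The proof for $\delta>0$ is the same: the weak Harnack inequality, applied to $v^--\inf v+\delta$ or to $\sup v+\delta-v^+$, reduces the oscillation by a fixed factor up to an error $C\delta$.

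\subsection{The function $w$}
The group $SO(3)$ acts on $\R^5$ by conjugation. Every orbit meets the plane $\Pi$ of diagonal matrices. We identify $re^{i\phi}\in\mathbb C$ with the diagonal matrix with entries
\[
\sqrt{2/3}\;r\cos\phi_j,\qquad \phi_j=\phi+2\pi j/3,\quad j=0,1,2 .
\]
The orbits are parametrized by $r=|x|$ and $\phi\in[0,\pi/3]$, and $w=r^d\cos3\phi$. Let $Z=\{r\sin3\phi=0\}$ be the set of matrices with a multiple eigenvalue. We use the same letter for its product with $\R^{n-5}$ and with the time axis.

Let $J_j$ generate the rotations about the $j$-th axis, so that $J_j$ acts on every representation of $SO(3)$. Let $e_j\in\R^5$ be the unit symmetric off-diagonal matrix whose $j$-th row vanishes, and put $n_j=ie^{-2\pi ij/3}\in\Pi$. For $x\in\Pi$ we have $\langle x,n_j\rangle=r\sin\phi_j$, and
\[
J_jx=\pm2r\sin\phi_j\,e_j,\qquad J_j^2x=-4r\sin\phi_j\,n_j .
\]
Let $V$ be an equivariant map from $\R^5$ to a representation of $SO(3)$. Differentiating the equivariance relation twice gives, on $\Pi\setminus Z$,
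\begin{equation}\label{ejej}
D^2V(e_j,e_j)=\frac{V_r}{r}+\frac{\cot\phi_j}{r^2}V_\phi+\frac{J_j^2V}{4r^2\sin^2\phi_j}.
\end{equation}
The diagonal subgroup of $SO(3)$ fixes $\Pi$ and acts on $e_0,e_1,e_2$ by three different nontrivial characters. So the $e_j$ are eigenvectors of $D^2w$. By \eqref{ejej}, the corresponding eigenvalues at $r=1$ are
\begin{equation}\label{mu}
\mu_j=(d-3)\cos3\phi-6\cos\phi_j .
\end{equation}
The restriction of $D^2w$ to $\Pi$ is
\[
\begin{pmatrix}d(d-1)\cos3\phi&-3(d-1)\sin3\phi\\-3(d-1)\sin3\phi&(d-9)\cos3\phi\end{pmatrix},
\]
with eigenvalues $\mu_+>\mu_-$. The other $n-5$ eigenvalues are zero. The six functions $\mu_0,\mu_1,\mu_2,\mu_\pm,0$ are real analytic on $[0,\pi/3]$, and no two are identical. We call $\phi\in(0,\pi/3)$ \emph{regular} if they take six different values at $\phi$. All but finitely many angles are regular.

For a symmetric matrix $B$, let $\lambda(B)$ be the vector of its eigenvalues in decreasing order. Define the closed cone
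\[
K=\{\lambda(D^2w(z)):x\neq0\}\cup\{0\}\subset\R^n .
\]
We need one result from the literature on singular solutions.

\begin{thm}[\cite{NV13}]\label{thm-NV}
For each $d\in(1,2]$, the function $\tr x^3/|x|^{3-d}$ solves, in the unit ball of $\R^5$, a uniformly elliptic equation which depends only on the eigenvalues of the Hessian.
\end{thm}

It follows that there is $c>0$ such that
\begin{equation}\label{hyp}
\sum_i(\lambda_i-\lambda_i')_+\ge c\sum_i|\lambda_i-\lambda'_i|\qquad\text{for all }\lambda,\lambda'\in K .
\end{equation}
For $n=5$ this is uniform ellipticity together with scaling. To pass to $n>5$, note that the left side equals $\int_\R(N_\lambda(s)-N_{\lambda'}(s))_+ds$, where $N_\lambda(s)=\#\{i:\lambda_i>s\}$. So neither side changes when the same number of zeros is inserted in $\lambda$ and $\lambda'$.

\section{Construction of the curvature function}\label{sec-F}

Fix the constants
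\[
\beta=20,\qquad\tau=\frac{18}{25},\qquad m=3\beta(1+\tau)=\frac{516}5 .
\]
They satisfy
\begin{equation}\label{189}
d(d+m)=9(1+\beta)=189 .
\end{equation}
Let $L$ be the $SO(3)$-invariant operator on $\R^5\setminus Z$ which at points of $\Pi$ is given by
\begin{equation}\label{L}
Lv=\tr_\Pi D^2v+\sum_ja_j\,D^2v(e_j,e_j),\qquad a_j=\beta\big(1-4\tau\sin^2\phi_j\cos2\phi_j\big).
\end{equation}
Its coefficients are smooth away from $Z$. It is uniformly elliptic, since $\beta(1-\tau/2)\le a_j\le\beta(1+4\tau)$. The identities
\[
a_j=\beta(1+\tau-2\tau\cos2\phi_j+\tau\cos4\phi_j),\qquad a_j\cot\phi_j=\beta(\cot\phi_j-\tau\sin4\phi_j)
\]
give $\sum a_j=m$ and $\sum a_j\cot\phi_j=3\beta\cot3\phi$. By \eqref{ejej}, on equivariant maps we therefore have
\begin{equation}\label{Lpolar}
LV=V_{rr}+\frac{1+m}rV_r+\frac1{r^2}\cA V,\qquad
\cA=\partial_\phi^2+3\beta\cot3\phi\,\partial_\phi+\sum_jc_jJ_j^2 .
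\end{equation}
Here, by the arithmetic-geometric mean inequality,
\begin{equation}\label{cj}
c_j=\beta\Big(\frac1{4\sin^2\phi_j}-\tau\cos2\phi_j\Big)\ge\beta\big(\sqrt{2\tau}-\tau\big)=\frac{48}5 .
\end{equation}
We have $\cA\cos3\phi=-9(1+\beta)\cos3\phi$, so $Lw=0$ by \eqref{189}. Moreover $a_j'=-8\beta\tau\cos3\phi\sin\phi_j$, so \eqref{mu} gives $\sum a_j'\mu_j=0$. Hence
\begin{equation}\label{tangent}
\mu_++\mu_-+\sum_ja_j\mu_j=0,\qquad \mu_+'+\mu_-'+\sum_ja_j\mu_j'=0 .
\end{equation}
These two relations allow $L$ to be the linearization of a nonlinear equation at $w$. Put
\[
\hat L=\frac n{m+n-3}\,(L+\Delta_y).
\]

\begin{prop}\label{prop-F0}
There is a uniformly elliptic Lipschitz function $F_0$ on the symmetric $n\times n$ matrices, depending only on the eigenvalues and positively homogeneous of degree one, such that
\begin{itemize}
\item[(i)] $F_0(B+sI)=F_0(B)+ns$ for all $s\in\R$;
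\item[(ii)] $F_0(D^2w)=0$ wherever $x\ne0$;
\item[(iii)] for every smooth $\varphi$, we have $F_0(D^2w+\epsilon D^2\varphi)=\epsilon\hat L\varphi+O(\epsilon^2)$, locally uniformly on the set where $x\neq0$ and $\phi$ is regular.
\end{itemize}
\end{prop}

\begin{proof}
Let $K'\subset K\setminus\{0\}$ be the part of $K$ coming from regular angles. For regular $\phi$, let $a(\phi)\in\R^n$ have the entry $a_j$ in the position of $\mu_j$, and $1$ in all other positions. At $r=1$,
\[
\tr D^2w=(d-3)(d+6)\cos3\phi,\qquad |D^2w|^2=C_1+C_2\cos^23\phi,
\]
with $C_1>0$. So $\sum\lambda_i/|\lambda|$, restricted to $K$, is a function of $\phi$ whose derivative does not vanish on $(0,\pi/3)$. Inverting it, we extend $\phi$ to a smooth function $\phi(\lambda)$ of degree zero, with regular values, on an open cone $\mathcal O$ with $\mathcal O\cap K=K'$. Put
\[
g(\lambda)=a(\phi(\lambda))\cdot\lambda\ \text{ on }\mathcal O,\qquad g=0\ \text{ on }K\setminus K' .
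\]
By \eqref{tangent}, $g=0$ and $\nabla g=a$ on $K'$.

Let $q(\zeta)=\max\{b\cdot\zeta:b\in[\frac12,\Theta]^n\}$. By \eqref{hyp} we can fix $\Theta>\beta(1+4\tau)$ so large that $q(\mu-\mu')\ge|\mu-\mu'|$ for $\mu,\mu'\in K$. For $\mu\in K'$ choose $R(\mu)>0$, homogeneous of degree one in $\mu$, such that $B_{R(\mu)}(\mu)\subset\mathcal O$ and $\nabla g\in[\frac12,\Theta]^n$ on this ball. Put $R=0$ on $K\setminus K'$. Let $E$ be the union of the closed balls $\bar B_{\epsilon R(\mu)}(\mu)$, $\mu\in K$. We claim that, for small $\epsilon$,
\begin{equation}\label{gq}
g(\lambda)-g(\lambda')\le q(\lambda-\lambda')\qquad\text{for }\lambda,\lambda'\in E .
\end{equation}
Let the two points lie in the balls with centres $\mu,\mu'$, and let $R$ be the larger of $R(\mu)$, $R(\mu')$. If both points lie in the ball of radius $R$ about the corresponding centre, \eqref{gq} follows from the mean value theorem. Otherwise $|\mu-\mu'|\ge(1-\epsilon)R$. Then $q(\lambda-\lambda')\ge(1-C\epsilon)R$, while $|g(\lambda)-g(\lambda')|\le C\epsilon R$. This proves the claim.

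Since $q$ is subadditive,
\[
f(\lambda)=\inf_{\lambda'\in E}\big(g(\lambda')+q(\lambda-\lambda')\big)
\]
extends $g|_E$ to $\R^n$ and satisfies \eqref{gq} everywhere. So $\frac12\le\partial_if\le\Theta$, and $f$ is homogeneous of degree one. Define $F_0(B)=ns$, where $s$ is the unique number with $f(\lambda(B-sI))=0$. The ordered eigenvalues are monotone in $B$, so $F_0$ is uniformly elliptic. Properties (i) and (ii) are clear.

Near each point of $K'$, the function $F_0$ is smooth in the ordered eigenvalues, and its gradient on $K'$ is $na/\sum a_i=na/(m+n-3)$. There the five nonzero eigenvalues are simple, and the zero eigenvalues all have the same weight. First order perturbation of the eigenvalues gives (iii).
\end{proof}

The function $F_0$ is only Lipschitz, but nothing below is affected by a small change in it. Write $f_0(\lambda)=F_0(\operatorname{diag}\lambda)$, and let $\varsigma$ be a radial mollifier on $\R^n$. For small $h>0$,
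\[
\lambda\mapsto\int f_0(\lambda+h|\lambda|\xi)\,\varsigma(\xi)\,d\xi
\]
is smooth away from $0$, symmetric, homogeneous and strictly increasing. After normalization we obtain, for each $\eta_0>0$, a function $F$ which satisfies Assumption \ref{ass} and
\begin{equation}\label{FF0}
|F(\lambda)-f_0(\lambda)|\le\eta_0|\lambda| .
\end{equation}
Ordinary mollification of $f_0$ gives, for each $\eta>0$, a smooth uniformly elliptic operator $G$, depending only on the eigenvalues, with
\begin{equation}\label{GF0}
|G-F_0|\le\eta .
\end{equation}

\section{The linearized equation}\label{sec-lin}

By a \emph{solution} of $v_t=\hat Lv$, or of $Lv=0$, we mean a continuous function which is smooth and satisfies the equation away from $Z$. Let $\cE$ be the span of the functions
\begin{equation}\label{E}
1,\qquad z_i,\qquad\partial_iw,\qquad w,\qquad\langle Bz,Dw\rangle\quad(B\in\mathfrak{so}(n)).
\end{equation}
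These are the variations of $w$ under addition of affine functions, translations, multiplication by constants and rotations. By Proposition \ref{prop-F0} and continuity, they are time-independent solutions. They are homogeneous of degree at most $d$. Define $d_*\in(d,2)$ by
\[
d_*(d_*+m)=190 .
\]
The aim of this section is to show that $\cE$ contains every solution of growth at most $d_*$.

\subsection{Removability of $Z$}
The function $\Psi=1/(r^3\sin3\phi)$ tends to $+\infty$ at $Z$. By \eqref{Lpolar},
\begin{equation}\label{Psi}
r^2L\Psi=\big(18-3m-9(\beta-2)\cot^23\phi\big)\Psi<0 .
\end{equation}

\begin{lem}\label{lem-remove}
Every solution of $v_t=\hat Lv$ satisfies $\cM^-(D^2v)\le v_t\le\cM^+(D^2v)$, including on $Z$. In particular, \textup{(V3)} applies to it with $\delta=0$.
\end{lem}

\begin{proof}
Suppose that $v-\varphi$ has a strict local maximum at $p$. Then $v-\varphi-\epsilon\Psi$ has local maxima at points $p_\epsilon\notin Z$, with $p_\epsilon\to p$. By \eqref{Psi}, $\varphi_t\le\hat L\varphi\le\cM^+(D^2\varphi)$ at $p_\epsilon$. Now let $\epsilon\to0$. The other inequality follows by changing the sign of $v$.
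\end{proof}

\subsection{A Liouville theorem}

\begin{prop}\label{prop-ell}
Let $v$ solve $Lv=0$ on $\R^5$, with $|v|\le C(1+|x|)^{d_*}$. Then $v$ is a linear combination of $1$, $x_i$, $\partial_iw$, $w$ and $\langle Bx,Dw\rangle$, $B\in\mathfrak{so}(5)$.
\end{prop}

\begin{proof}
Let $W_l$ be the real irreducible representation of $SO(3)$ of dimension $2l+1$. For $e\in W_l$, the map
\[
V(x)=\int_{SO(3)}v(k^{-1}x)\,ke\,dk
\]
is an equivariant solution with the same growth. The projection of $v$ to the $l$-th isotypic component is a combination of components of such maps. So it is enough to find all equivariant solutions $V$ of this growth. On $\Pi$, such a map takes values in the subspace $E_l\subset W_l$ fixed by the diagonal subgroup. For $l=0,1,2,3$ the dimension of $E_l$ is $1,0,2,1$. In particular $V=0$ if $l=1$.

\emph{Case $l\ge4$.} We have $-\sum J_j^2=l(l+1)\ge20$. By \eqref{Lpolar}, \eqref{cj} and Kato's inequality,
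\[
L|V|\ge192\,r^{-2}|V|\qquad\text{on }\{V\ne0\}\setminus Z .
\]
Let $d'>d_*$ be defined by $d'(d'+m)=192$, so that $Lr^{d'}=192\,r^{d'-2}$. For $\epsilon>0$, the function $|V|-\epsilon(r^{d'}+\Psi)$ tends to $-\infty$ at $Z$ and at infinity. At a positive maximum we would have
\[
0\ge L\big(|V|-\epsilon(r^{d'}+\Psi)\big)\ge192\,r^{-2}\big(|V|-\epsilon r^{d'}\big)>0 .
\]
So there is no positive maximum, and letting $\epsilon\to0$ gives $V=0$.

\emph{Case $l=0,2,3$.} We have $E_0=\R$ and $E_2=\Pi$. In the model of harmonic polynomials on $\R^3$, $E_3$ is spanned by the product of the three coordinates. Let $s_j$ be the reflection of $\Pi$ in $n_j^\perp$. Let it act on $E_0,E_2,E_3$ as $1,s_j,-1$, respectively. In each case $J_j^2=-2(1-s_j)$ on $E_l$. Write
\[
\cA=\cA_0-\beta\tau\mathcal T,\qquad\mathcal T=\sum_j\cos2\phi_j\,J_j^2 .
\]
Then $\mathcal T=0$ for $l=0,3$, and $\mathcal T\xi=3e^{2i\phi}\bar\xi$ for $l=2$. Both $\cA_0$ and $\mathcal T$ are symmetric on smooth functions for the measure $\sin^\beta3\phi\,d\phi$ on $(0,\pi/3)$, and $-\cA\ge0$.

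The operator $\cA_0$ is the angular part of a Dunkl Laplacian \cite{Du}, and we recall how to diagonalize it. Let $p:\Pi\to E_l$ be a homogeneous polynomial of degree $k$ with $p\circ s_j=s_jp$ for all $j$. Then
\[
\Delta p+\beta\sum_j\left(\frac{\partial_{n_j}p}{\langle x,n_j\rangle}-\frac{p-p\circ s_j}{2\langle x,n_j\rangle^2}\right)
\]
is a polynomial of the same kind, of degree $k-2$. On the unit circle it equals $k(k+3\beta)p+\cA_0p$. Let $\mathcal P_k$ consist of the restrictions to the circle of all such polynomials of degree at most $k$, and their sums. Then $-\cA_0$ preserves $\mathcal P_k$ and acts on $\mathcal P_k/\mathcal P_{k-1}$ as $k(k+3\beta)$.

The union of the $\mathcal P_k$ is the real span of the functions listed below, and it is dense in the weighted $L^2$ space. We can read off the spectrum of $-\cA_0$:
\[
\begin{array}{lll}
l=0:&\cos k\phi,\ k=0,3,6,\dots&\text{eigenvalues }0,\ 189,\ 396,\dots\\
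l=2:&e^{ik\phi},\ k=1,-2,4,-5,\dots&\text{eigenvalues }61,\ 124,\ 256,\dots\\
l=3:&\sin k\phi,\ k=3,6,\dots&\text{eigenvalues }189,\ 396,\dots
\end{array}
\]
For $l=2$ we have $\mathcal Te^{ik\phi}=3e^{i(2-k)\phi}$, so $\mathcal T$ preserves each $\mathcal P_{3k+1}$. The norm of $\beta\tau\mathcal T$ is $43.2$. By the min-max principle on these spaces, the third eigenvalue of $-\cA$ is at least $256-43.2>190$. In summary, $-\cA$ has a complete orthogonal system of trigonometric eigenfunctions. The number of its eigenvalues in $[0,190]$ is at most $2,2,1$ for $l=0,2,3$.

Let $-\cA\xi=\Lambda\xi$ with $\xi$ in this system, and put
\[
c(r)=\int_0^{\pi/3}\langle V(re^{i\phi}),\xi(\phi)\rangle\sin^\beta3\phi\,d\phi .
\]
For $r$ in a compact subset of $(0,\infty)$, scaled interior estimates give $|D^kV|\le C(\sin3\phi)^{-k}$ for $k\le2$. Since $\beta=20$, we may differentiate under the integral and integrate by parts without boundary terms. We obtain $r^2c''+(1+m)rc'=\Lambda c$. As $c$ is bounded near $0$, it is a multiple of $r^\gamma$, where $\gamma\ge0$ and $\gamma(\gamma+m)=\Lambda$. The growth assumption forces $c=0$ if $\Lambda>190$.

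So the spaces of equivariant solutions have dimension at most $2,2,1$. These bounds are attained by the solutions in the statement. For $l=0$ we have $1$ and $w$, and for $l=2$ we have $x$ and $Dw$. For $l=3$, recall that $\mathfrak{so}(5)=W_1\oplus W_3$ with $W_1=\mathfrak{so}(3)$. The equivariant map $B\mapsto\langle Bx,Dw\rangle$ vanishes on $W_1$. It does not vanish on $W_3$, because $w$ is not radial.
\end{proof}

\begin{prop}\label{prop-liouville}
Let $v$ solve $v_t=\hat Lv$ on $\R^n\times(-\infty,0]$, with $\sup_{Q_R}|v|\le CR^{d_*}$ for $R\ge1$. Then $v\in\cE$.
\end{prop}

\begin{proof}
The equation is invariant under translations in $(y,t)$. So the difference of $v$ and a translate in $y$, or backwards in $t$, is again a solution. By Lemma \ref{lem-remove} and scaling, it has growth at most $R^{d_*-\vartheta}$. After finitely many such differences the exponent is negative, and the result is zero. Thus $v$ is a polynomial in $(y,t)$ for each $x$. Since $d_*<2$,
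\[
v=v_0(x)+\sum_ky_kv_k(x),
\]
where $Lv_0=Lv_k=0$. The function $v_0$ has growth at most $d_*$. Taking $|y|=1+|x|$, we see that $v_k$ has growth at most $d_*-1<1$. By Proposition \ref{prop-ell}, $v_0\in\cE$ and $v_k$ is a combination of $1$ and the $\partial_iw$. Finally, $y_k\,\partial w/\partial x_i$ is one of the rotation fields in \eqref{E}.
\end{proof}

We turn this into a decay estimate by Simon's scaling argument \cite{Sim}. Put
\[
e(v,r)=\min_{p\in\cE}\ \sup_{Q_r}|v-p| .
\]

\begin{lem}\label{lem-decay}
There is $C=C(n)$ such that every solution of $v_t=\hat Lv$ in $Q_1$ with $|v|\le1$ satisfies $e(v,r)\le Cr^{d_*}$ for $0<r\le1$.
\end{lem}

\begin{proof}
If not, there are solutions $v_k$ and radii $r_k$ such that
\[
r_k^{-d_*}e(v_k,r_k)\ge\tfrac12\sup_{r_k\le r\le1}r^{-d_*}e(v_k,r)\to\infty .
\]
In particular $r_k\to0$. Let $p_k\in\cE$ realize $e(v_k,r_k)$, and put
\[
\hat v_k(z,t)=\frac{(v_k-p_k)(r_kz,r_k^2t)}{e(v_k,r_k)} .
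\]
Then $\sup_{Q_1}|\hat v_k|=e(\hat v_k,1)=1$, and $e(\hat v_k,R)\le2R^{d_*}$ for $1\le R\le1/r_k$. Every $p\in\cE$ satisfies $\sup_{Q_R}|p|\le C(R/r)^d\sup_{Q_r}|p|$ for $r\le R$. Since $d<d_*$, comparing the best approximations on consecutive dyadic cylinders and summing gives $\sup_{Q_R}|\hat v_k|\le CR^{d_*}$. By Lemma \ref{lem-remove}, a subsequence converges locally uniformly to a solution $\hat v$ with this growth and with $e(\hat v,1)=1$. This contradicts Proposition \ref{prop-liouville}.
\end{proof}

\section{Stability of the singularity}\label{sec-stab}

For small $\eta>0$, the operators $F^\pm(B)=F_0(B)\pm\eta|B|$ are uniformly elliptic, with constants independent of $\eta$. Let $\cS(\eta)$ be the class of continuous functions on $Q_1$ which satisfy
\begin{equation}\label{class}
F^-(D^2u)-\eta\le u_t\le F^+(D^2u)+\eta .
\end{equation}

\begin{thm}\label{thm-stab}
For each $\gamma\in(4/5,1)$ there is $\epsilon_0>0$ such that the following holds. If $u\in\cS(\epsilon_0^2)$ and $|u-w|\le\epsilon_0$ in $Q_1$, then $u(\cdot,0)\notin C^{1,\gamma}(\bar B_{1/2})$.
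\end{thm}

We begin with two barriers. The Hessian of $|x|^d$ is nonnegative, and its trace is $d(d+3)|x|^{d-2}$. Also $|D^2w|\le C|x|^{d-2}$. So there is $C_0=C_0(n)$ such that $w^\pm=w\mp C_0\eta|x|^d$ satisfy
\begin{equation}\label{barrier}
F^+(D^2w^+)\le0\le F^-(D^2w^-)\qquad\text{for }x\neq0 .
\end{equation}
We assume that $C_0\eta<1/2$. Then $w^\pm$ are $C^1$, homogeneous of degree $d<2$ in $x$, and take both signs. Hence no $C^2$ function touches them from either side at a point with $x=0$. In particular \eqref{barrier} holds everywhere in the viscosity sense.

\begin{lem}\label{lem-step}
There is $\theta\in(0,1/8]$ such that for every $s_0\in(\theta^{2-d},1)$, the following holds for all sufficiently small $\epsilon$. If $u\in\cS(\epsilon^2)$ and $|u-w|\le\epsilon$ in $Q_1$, then there are $z_0\in B_{1/4}$, $O\in SO(n)$, $s\ge s_0$ and an affine function $\ell(z)$ such that
\begin{equation}\label{tildeu}
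\tilde u(z,t)=\frac{(u-\ell)(z_0+\theta Oz,\theta^2t)}{s\,\theta^d}
\end{equation}
again satisfies $\tilde u\in\cS(\epsilon^2)$ and $|\tilde u-w|\le\epsilon$ in $Q_1$.
\end{lem}

\begin{proof}
The operators $F^\pm$ are homogeneous and rotation invariant, and $\theta^{2-d}/s\le1$. So $\tilde u\in\cS(\epsilon^2)$ for any such choice. Only the bound on $\tilde u-w$ needs proof.

Since $d_*>d$, Lemma \ref{lem-decay} allows us to fix $\theta$ such that every solution of $v_t=\hat Lv$ in $Q_{1/2}$ with $|v|\le1$ satisfies
\begin{equation}\label{theta}
e(v,2\theta)\le\tfrac14\theta^d .
\end{equation}
Suppose that the lemma fails for $u_k$ with $\epsilon_k\to0$. Put $v_k=(u_k-w)/\epsilon_k$ and $v_k^\pm=(u_k-w^\pm)/\epsilon_k$, with $\eta=\epsilon_k^2$ in the definition of $w^\pm$. By \eqref{barrier} and (V1), these functions satisfy the hypotheses of (V3) with $\delta=C\epsilon_k$. So a subsequence of $v_k$ converges uniformly on $Q_{1/2}$ to a continuous function $v$ with
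\begin{equation}\label{pucci}
\cM^-(D^2v)\le v_t\le\cM^+(D^2v).
\end{equation}

We claim that $v$ solves $v_t=\hat Lv$. Let $N$ be the closed set of measure zero where $x=0$ or $\phi$ is not regular. Suppose that $v-\varphi$ has a strict local maximum at a point outside $N$. Then $u_k-w-\epsilon_k\varphi$ has a local maximum at a nearby point, where
\[
\epsilon_k\varphi_t\le F_0(D^2w+\epsilon_kD^2\varphi)+C\epsilon_k^2 .
\]
Proposition \ref{prop-F0}(iii) gives $\varphi_t\le\hat L\varphi$ in the limit. So $v_t\le\hat Lv$ outside $N$.

Now suppose that $v-\varphi$ has a strict local maximum at a point of $N\setminus Z$ where $\varphi_t>\hat L\varphi$. The coefficients of $\hat L$ are continuous there. So in a small cylinder, $v'=v-\varphi$ satisfies $v'_t\le\cM^+(D^2v')$ outside $N$. By \eqref{pucci}, it satisfies $v'_t\le\cM^+(D^2v')+C$ everywhere in the cylinder. We can therefore apply (V2) with a continuous $\psi\ge C\mathbf 1_N$ of arbitrarily small $L^{n+1}$ norm. This contradicts the strict maximum.

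The reverse inequality is proved in the same way. Thus $v_t=\hat Lv$ outside $Z$ in the viscosity sense. The coefficients are smooth there, so $v$ is smooth there too, and the claim follows.

By \eqref{theta}, there is
\[
p=\ell_0-\langle b,Dw\rangle+cw-\langle Bz,Dw\rangle\in\cE
\]
with $|v-p|\le\theta^d/4$ on $Q_{2\theta}$. Here $\ell_0$ is affine and $B\in\mathfrak{so}(n)$. Since $w\in C^1$, we have, uniformly on $B_1$,
\[
w+\epsilon_kp=\epsilon_k\ell_0+(1+\epsilon_kc)\,w\big(e^{-\epsilon_kB}(z-\epsilon_kb)\big)+o(\epsilon_k).
\]
Take $z_0=\epsilon_kb$, $O=e^{\epsilon_kB}$, $s=1+\epsilon_kc$ and $\ell=\epsilon_k\ell_0$ in \eqref{tildeu}. Then $|\tilde u_k-w|\le(\frac14+o(1))\epsilon_k$ in $Q_1$. For large $k$ this contradicts the choice of $u_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stab}]
Fix $d'$ with $d<d'<1+\gamma$, and let $s_0=\theta^{d'-d}$. Let $2c_0>0$ be the distance in $C(\bar B_1)$ from $w$ to the affine functions. Choose $\epsilon_0\le c_0$ so small that Lemma \ref{lem-step} applies. Iterating the lemma, we find balls $B_{\theta^k}(z_k)\subset B_{1/2}$ with
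\[
\inf_{\ell\text{ affine}}\ \sup_{B_{\theta^k}(z_k)}|u(\cdot,0)-\ell|\ge c_0\,(s_0\theta^d)^k=c_0\theta^{kd'}\qquad(k\ge1).
\]
For a $C^{1,\gamma}$ function the left side would be $O(\theta^{k(1+\gamma)})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-pde}]
Take $\epsilon=\epsilon_0/2$, and let $G$ satisfy \eqref{GF0} with $\eta=\min(\epsilon_0^2,\epsilon_0/2)$. By Proposition \ref{prop-F0}, the function $w+\epsilon+\eta(1-|z|^2)$ is a strict supersolution of $G(D^2u)=0$, and $w-\epsilon-\eta(1-|z|^2)$ is a strict subsolution. As before, there are no test functions at $x=0$. In both (i) and (ii), comparison gives $|u-w|\le\epsilon_0$ everywhere. Now apply Theorem \ref{thm-stab}, regarding $u$ as independent of $t$ in case (i) and translating time in case (ii).
\end{proof}

For the geometric flow we need a version in which only the initial values are close to $w$.

\begin{prop}\label{prop-cauchy}
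There are $u_0\in C_c^\infty(\R^n)$ and $\eta>0$, depending only on $n$, with the following property. For every $M>0$ there is $R>1$ such that no smooth function $u$ on $\bar B_R\times[-1,0]$ satisfies
\begin{equation}\label{cauchy}
|u|\le M,\qquad|u(\cdot,-1)-u_0|\le\eta,\qquad|u_t-F_0(D^2u)|\le\eta(1+|D^2u|).
\end{equation}
\end{prop}

\begin{proof}
Let $\epsilon_0<1$ be given by Theorem \ref{thm-stab} for $\gamma=9/10$, and put $\epsilon_1=\epsilon_0/(100n)$. Since $d<2$, there is $u_0\in C_c^\infty$ with $|u_0-w|\le\epsilon_1(1+|z|^2)$ on $\R^n$. Choose $\eta\le\epsilon_0^2$ with $(1+C_0)\eta<\epsilon_1$. Then choose $R>1$ with $3\epsilon_1R^2-2R^d>M$.

Suppose that $u$ satisfies \eqref{cauchy}, and put
\[
\psi=3\epsilon_1(1+|z|^2)+10n\epsilon_1(t+1).
\]
Then $u<w^++\psi$ on the parabolic boundary. A first point of contact cannot have $x=0$, because $u$ is smooth. At any other first point of contact, \eqref{barrier} gives
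\[
10n\epsilon_1\le u_t\le F^+(D^2w^++6\epsilon_1I)+\eta\le6n\epsilon_1+6\sqrt n\,\epsilon_1\eta+\eta<10n\epsilon_1 .
\]
So $u<w^++\psi$ throughout, and in the same way $u>w^--\psi$. Hence $|u-w|\le\epsilon_0$ in $Q_1$. Since $u(\cdot,0)$ is smooth, this contradicts Theorem \ref{thm-stab}.
\end{proof}

\section{Flow in space forms}\label{sec-flow}

In this section we prove Theorem \ref{thm-flow}. The expanding and contracting flows are treated together. Let $\Sigma$ be a closed embedded strictly convex hypersurface. On a tubular neighbourhood $\{|\varrho|\le2\varrho_0\}$ of $\Sigma$, let $\varrho$ be the signed distance, positive outside, and let $\pi$ be the projection to $\Sigma$. Put
\[
Y=\bar\nabla\varrho,\qquad\chi=\langle Y,\nu\rangle,\qquad\zeta=\log|\Phi(F_\Sigma)|\circ\pi,
\]
where $F_\Sigma$ is the value of $F$ on $\Sigma$.

\subsection{Gradient and speed estimates}
The following estimates do not depend on any bound for the curvature.

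\begin{lem}\label{lem-speed}
Let $F$ satisfy Assumption \ref{ass}. There are $t_0,C>0$, depending only on $F$, $\alpha$ and $\Sigma$, with the following property. Suppose that $M_0$ is a normal graph over $\Sigma$ on which
\[
|\varrho|\le\varrho_0/2,\qquad\chi\ge\chi_0\ge\tfrac{19}{20},\qquad\big|\log|\Phi|-\zeta\big|\le b\le1 .
\]
Then for $t<\min(T,t_0)$, the hypersurface $M_t$ is a normal graph over $\Sigma$, and
\[
|\varrho|\le\max_{M_0}|\varrho|+Ct,\qquad\chi\ge\chi_0-Ct,\qquad\big|\log|\Phi|-\zeta\big|\le b-2\log\chi_0+Ct .
\]
\end{lem}

\begin{proof}
It is enough to prove the estimates as long as $|\varrho|\le\varrho_0$, $\chi\ge9/10$ and $|\log|\Phi|-\zeta|\le2$, since for small $t_0$ they improve these three bounds. During this time $F$ lies between positive constants, and $Q\ge c|A|^2$. The map $\pi\circ X$ is a local diffeomorphism homotopic to a diffeomorphism, so $M_t$ is a graph. The estimate for $\varrho$ follows from the bound on the speed.

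Write $\|\nabla f\|^2=\dot\Phi\dot F^{ij}\nabla_if\nabla_jf$. Since $\dot F^{ij}h_{ij}=F$, we have $\cL\zeta=O(1)$. By the Codazzi equation and \eqref{evol},
\begin{gather*}
\nabla_i\chi=h_i^k\langle Y,\partial_k\rangle+O(1),\qquad\partial_t\chi=\langle Y,\nabla\Phi\rangle+O(1),\\
\nabla_i\nabla_j\chi=\langle Y,\nabla h_{ij}\rangle-h_i^kh_{kj}\chi+O(1+|A|).
\end{gather*}
Therefore
\begin{equation}\label{chi}
\cL\chi=Q\chi+O(1+|A|),\qquad\|\nabla\log\chi\|^2\le\tfrac14Q+C(1+|A|),
\end{equation}
where we used $(1-\chi^2)/\chi^2<1/4$. In particular $\cL\chi\ge-C$, which gives the estimate for $\chi$. Next, by \eqref{evol},
\[
\cL\log|\Phi|=Q+\|\nabla\log|\Phi|\|^2+O(1).
\]
So $\cL(\log|\Phi|-\zeta)\ge-C$, which gives the lower bound for $\log|\Phi|-\zeta$.

For the upper bound, consider $\omega=\log|\Phi|-\zeta-2\log\chi$. At a spatial maximum of $\omega$ we have $\nabla\log|\Phi|=\nabla\zeta+2\nabla\log\chi$, so $\|\nabla\log|\Phi|\|^2\le5\|\nabla\log\chi\|^2+C$. By \eqref{chi}, at this point
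\[
\cL\omega\le-Q+3\|\nabla\log\chi\|^2+C(1+|A|)\le-\tfrac14Q+C(1+|A|)\le C .
\]
As $\chi\le1$, the upper bound follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm-flow}}
Let $u_0$ and $\eta$ be as in Proposition \ref{prop-cauchy}. We shall choose a small $a=a(n,\alpha,\epsilon)>0$, and then a small $\eta_0=\eta_0(n,\alpha,\epsilon)>0$. We let $F$ be any function which satisfies Assumption \ref{ass} and \eqref{FF0}. Below, $C_*$ denotes constants which depend only on $n$ and $\alpha$.

\emph{Step 1: the initial hypersurfaces.} We may assume that $\Sigma$ has an umbilic point $p$. Indeed, in normal coordinates of the ambient space at any $p\in\Sigma$, write $\Sigma$ as the graph of $\psi$, with $D\psi(0)=0$ and $B=D^2\psi(0)>0$. Add to $\psi$ the function $\frac12\xi(|z|)\langle(I-B)z,z\rangle$. Here $\xi$ is a logarithmic cutoff with small support: $0\le\xi\le1$, $\xi=1$ near $0$, and $s|\xi'(s)|+s^2|\xi''(s)|$ is small. The Hessian of the sum is close to $(1-\xi)B+\xi I$. So the new hypersurface is strictly convex, umbilic at $p$, and as close to $\Sigma$ in $C^1$ as we wish. It suffices to prove the theorem for it, with a smaller $\delta$.

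Let $\lambda_0>0$ be the principal curvature of $\Sigma$ at $p$, and let $z$ be normal coordinates on $\Sigma$ centred at $p$. For small $\sigma>0$, let $\mathcal U_\sigma$ be the set of graphs $\{\varrho=-U_0\}$ of smooth functions $U_0$ with
\begin{equation}\label{data}
\big\|U_0-a\lambda_0\sigma^2u_0(z/\sigma)\big\|_{C^2(\Sigma)}<\sigma^3 .
\end{equation}
This set is open in $C^2$. We write $o(1)$ for quantities which tend to zero as $\sigma\to0$, uniformly on $\mathcal U_\sigma$, with everything else fixed.

For each fixed $R$, let $U$ be a function whose $C^1$ norm is $o(1)$. On $\{|z|\le R\sigma\}$, the principal curvatures of the graph $\{\varrho=-U\}$ are the eigenvalues of a symmetric matrix of the form
\begin{equation}\label{weing}
\lambda_0I+D^2U+o(1)\big(1+|D^2U|\big).
\end{equation}
So on the support of $u_0(z/\sigma)$, the principal curvatures of $M_0\in\mathcal U_\sigma$ differ from $\lambda_0$ by at most $C_*a\lambda_0+o(1)$. Elsewhere they differ from those of $\Sigma$ by $o(1)$. For small $a$ and $\sigma$, the hypersurface $M_0$ is therefore strictly convex. If $\Sigma$ is a geodesic sphere, its pinching ratio is less than $1+\epsilon$.

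By \eqref{FF0}, Lemma \ref{lem-speed} applies to $M_0$ with $\chi_0=1-o(1)$ and $b=C_*(a+\eta_0)$.

\emph{Step 2: the equation at scale $\sigma$.} Let $\Phi_0$ and $\Phi_1>0$ be the values of $\Phi$ and $\dot\Phi$ at $F=n\lambda_0$. We claim that for small $\sigma$,
\begin{equation}\label{T}
T\le\sigma^2/\Phi_1\qquad\text{for every }M_0\in\mathcal U_\sigma .
\end{equation}
Suppose not. By Lemma \ref{lem-speed}, $M_t=\{\varrho=-U(\cdot,t)\}$ for $0\le t\le\sigma^2/\Phi_1$, where
\[
\|U(\cdot,t)\|_{C^1}=o(1),\qquad U_t=\Phi/\chi .
\]
Define
\[
u(z,t)=\frac{U(\sigma z,t')-\Phi_0t'}{a\lambda_0\sigma^2},\qquad t'=\frac{\sigma^2(1+t)}{\Phi_1},\qquad-1\le t\le0 .
\]
Then
\[
D^2U=a\lambda_0D^2u,\qquad u_t=\frac{U_t-\Phi_0}{a\lambda_0\Phi_1}.
\]
The speed is bounded on all of $M_t$, and $u_0$ is bounded. So $|u|\le M$ with $M$ independent of $\sigma$. Fix the radius $R$ which Proposition \ref{prop-cauchy} gives for this $M$. By \eqref{data}, $|u(\cdot,-1)-u_0|=o(1)$.

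On $\{|z|\le R\sigma\}$, Lemma \ref{lem-speed} gives $|F-n\lambda_0|\le C_*(a+\eta_0)\lambda_0$. Since $\Phi$ is a power of $F$ up to sign, and $\chi=1-o(1)$,
\[
\Big|\frac{U_t-\Phi_0}{\Phi_1}-(F-n\lambda_0)\Big|\le C_*(a+\eta_0)|F-n\lambda_0|+o(1).
\]
By \eqref{weing}, \eqref{FF0} and Proposition \ref{prop-F0}(i),
\[
\big|F-n\lambda_0-F_0(D^2U)\big|\le C_*\eta_0\big(\lambda_0+|D^2U|\big)+o(1)\big(1+|D^2U|\big).
\]
We combine these two estimates and divide by $a\lambda_0$. On $\bar B_R\times[-1,0]$ this gives
\[
|u_t-F_0(D^2u)|\le C_*(a+\eta_0)|D^2u|+C_*\frac{\eta_0}a+o(1)\big(1+|D^2u|\big).
\]
Now choose $a$ so that $C_*a\le\eta/4$, and then $\eta_0\le a$ so that $C_*\eta_0/a\le\eta/4$. These choices, and hence $F$, do not depend on $\kappa$, $\Sigma$ or $\delta$. For small $\sigma$, the smooth function $u$ satisfies \eqref{cauchy}. This contradicts Proposition \ref{prop-cauchy} and proves \eqref{T}.

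\emph{Step 3: conclusion.} Take $\mathcal U=\mathcal U_\sigma$ with $\sigma$ small. Then $T<\delta$ by \eqref{T}, and Lemma \ref{lem-speed} gives (ii) and (iii).

Suppose that $|\nabla A|$ were bounded on $[0,T)$. At a maximum point of $\varrho$ on $M_t$, the principal curvatures are bounded below. Since $F$ is bounded and uniformly elliptic, $|A|$ is bounded at that point. The intrinsic diameter of $M_t$ is bounded by (ii), so $|A|$ is bounded on all of $M_t$. Hence $U(\cdot,t)$ is bounded in $C^3$, and $F$ is bounded below by (iii). Short time existence and the Schauder estimates would then continue the smooth solution past $T$. This contradiction proves (i), and completes the proof of Theorem \ref{thm-flow}. \qed

\end{document}
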